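\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}

\title{The H\"older exponent in the Brjuno interpolation of the semi-standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(\alpha)$ be the radius of convergence of the linearization of the semi-standard map with rotation number $\alpha$, and let $B$ be the Brjuno function. Davie proved that $\Upsilon=\log r+2B$ is bounded, and a conjecture going back to Marmi, Moussa and Yoccoz predicts that it is $1/2$-H\"older continuous. We prove that $\Upsilon$ has a continuous extension whose pointwise H\"older exponent equals $1/2$ at almost every point, including every algebraic irrational, and is at most $1/2$ at every irrational. Its graph has box dimension $3/2$ over every interval. The uniform H\"older bound remains open. The main tool is a formula for all Taylor coefficients of the linearization, accurate up to a factor $\exp(O(\log^3 n))$ uniformly in $\alpha$.
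\end{abstract}

\maketitle

\section{Introduction and statement of results}

The semi-standard map is the symplectic map of $\mathbb{C}^2$ given by
\[
(x,y)\mapsto (x+y+ie^{ix},\,y+ie^{ix}).
\]
It arises from the standard map by keeping only the positive frequency of the sine. An invariant curve with irrational rotation number $\alpha$ is parametrized by $x=\theta-iu(e^{i\theta})$, where $u(z)=\sum_{n\ge1}u_nz^n$ solves
\[
u(e^{2\pi i\alpha}z)-2u(z)+u(e^{-2\pi i\alpha}z)=-ze^{u(z)}.
\]
Writing $v(z)=ze^{u(z)}=\sum_{n\ge1}v_nz^n$, this equation becomes
\begin{equation}\label{rec}
u_n=w(n\alpha)\,v_n,\qquad w(x):=\frac1{4\sin^2\pi x}.
\end{equation}
It determines the positive numbers $u_n=u_n(\alpha)$ and $v_n=v_n(\alpha)$. The radius of convergence $r(\alpha)$ of $u$ is called the critical function of the map.

The size of $r(\alpha)$ is governed by the continued fraction of $\alpha$. Let $p_k/q_k$ be the convergents, $\delta_k=|q_k\alpha-p_k|$ and $\delta_{-1}=1$. The Brjuno function is
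\[
B(\alpha):=\sum_{k\ge0}\delta_{k-1}\log\frac{\delta_{k-1}}{\delta_k},
\]
and $\alpha$ is a Brjuno number if $B(\alpha)<\infty$. Following work of Marmi \cite{marmi}, Davie \cite{davie} proved that $r(\alpha)>0$ exactly for the Brjuno numbers, and that on this set
\[
\Upsilon(\alpha):=\log r(\alpha)+2B(\alpha)
\]
is bounded, although both summands are unbounded on every interval. For the standard map, see Marmi and Stark \cite{ms} and Berretti and Gentile \cite{bg}.

The computations in \cite{marmi} indicated that $\Upsilon$ is continuous. Marmi, Moussa and Yoccoz \cite{mmy} found that regular perturbations of the functional equation of the Brjuno function change its solution by a $1/2$-H\"older function. This led to the conjecture that error terms such as $\Upsilon$ are $1/2$-H\"older continuous; see \cite{mm} for a formulation that covers the semi-standard map.

Progress on this conjecture has concerned the analogous function for the polynomial $e^{2\pi i\alpha}z+z^2$. Buff and Ch\'eritat showed that it is continuous \cite{bc}, and that no exponent above $1/2$ is possible (see the introduction of \cite{cc}). Cheraghi and Ch\'eritat \cite{cc} obtained the exponent $1/2$ for its restriction to numbers of high type, which form a null set. These proofs rest on one-dimensional complex dynamics. For the semi-standard map, Berretti, Marmi and Sauzin \cite{bms} computed the rescaled limit of $u$ at a resonance. Chavaudret and Marmi \cite{cm} extended Davie's bounds to more general nonlinearities, and noted that outside the quadratic family even continuity of the error term was open. We know of no regularity result for $\Upsilon$ in the literature beyond boundedness.

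Our main result is that $1/2$ is the exact H\"older exponent of $\Upsilon$ at almost every point. Recall that $\alpha$ is of \emph{Roth type} if $|\alpha-p/q|\gg_{\alpha,\varepsilon}q^{-2-\varepsilon}$ for every $\varepsilon>0$. Almost all real numbers and all real algebraic irrationals are of Roth type.

\begin{theor}\label{thm_main}
The function $\Upsilon$ extends to a continuous function on $\R$, which has the following properties.
\begin{enumerate}
\item[(i)] If $\alpha$ is of Roth type, then for every $\varepsilon>0$ and all real $h$ with $0<|h|\le1/2$,
\[
|\Upsilon(\alpha+h)-\Upsilon(\alpha)|\ll_{\alpha,\varepsilon}|h|^{1/2-\varepsilon}.
\]
If $\alpha$ is badly approximable, the right-hand side can be replaced by $|h|^{1/2}\log^2(1/|h|)$.
\item[(ii)] For every irrational $\alpha$,
\[
\limsup_{h\to0}\frac{|\Upsilon(\alpha+h)-\Upsilon(\alpha)|}{|h|^{1/2}}\ge\frac16 .
\]
\end{enumerate}
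\end{theor}

The graph of a $1/2$-H\"older function has box dimension at most $3/2$. We prove this global consequence of the conjecture, and show that equality holds.

\begin{theor}\label{thm_dim}
Over every compact interval of positive length, the graph of $\Upsilon$ has box dimension $3/2$.
\end{theor}

Both theorems depend on a two-sided estimate for the individual coefficients. Put
\begin{equation}\label{Kdef}
K(n):=2\sum_{k\ge0}\Big\lfloor\frac n{q_k}\Big\rfloor\log\frac{q_{k+1}}{q_k},\qquad n\ge0 .
\end{equation}
This is a simplified form of the counting function used by Davie \cite{davie}, which bounds $\log v_n$ from above with an error $O(n)$.

\begin{theor}\label{thm_coeff}
For every irrational $\alpha$ there is a real number $g(\alpha)=O(1)$ such that
\[
\log v_n(\alpha)=n\,g(\alpha)+K(n-1)+O\big(\log^3(2n)\big),\qquad n\ge1 .
\]
If $n=q_k$ for some $k$, the error is $O(\log^2(2n))$. All implied constants are absolute.
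\end{theor}

Theorem \ref{thm_coeff} also describes the invariant curve at the critical radius. By positivity of the coefficients, $u$ is continuous on $|z|\le r(\alpha)$; see \cite{tangerman}. Quadratic Siegel disks with smooth boundary are known to exist \cite{abc}. For the semi-standard map we obtain an arithmetic criterion for Gevrey smoothness.

\begin{theor}\label{thm_gevrey}
Let $\alpha$ be a Brjuno number and $s>1$. The function $\theta\mapsto u(r(\alpha)e^{i\theta})$ is of Gevrey class $s$ if and only if
\[
\liminf_{k\to\infty}\;q_k^{1-1/s}\sum_{j>k}\frac{\log q_{j+1}}{q_j}>0 .
\]
\end{theor}

\subsection*{Remarks on the theorems and open questions}

\begin{itemize}
\item We do not prove the full conjecture, which asks for the bound $C|h|^{1/2}$ with one constant for all $\alpha$. Our estimate of $\Upsilon(\alpha)-\Upsilon(p_k/q_k)$ in Proposition \ref{prop_approx} does not improve when the next partial quotient is large. For this reason we obtain no H\"older bound that is uniform on $\R$.
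\item The constant in Theorem \ref{thm_main}(i) depends on $\alpha$ only through its Diophantine constants, and $\alpha+h$ is unrestricted. By (ii), there is no interval on which $\Upsilon$ is H\"older with an exponent above $1/2$.
\item The values at rational points are given by the finite formula \eqref{rational_value}. For example, $\Upsilon(0)=\log(8\pi^2)$.
\item The condition in Theorem \ref{thm_gevrey} holds for all $s>1$ if the partial quotients satisfy $a_{k+1}=\lceil\exp(q_k/k^2)\rceil$ for $k\ge1$. This gives explicit rotation numbers with a smooth critical curve.
\item It would be interesting to know whether the error in Theorem \ref{thm_coeff} is $O(\log 2n)$.
\end{itemize}

\subsection*{Structure of the paper}
Section \ref{prereq} collects facts on continued fractions and on the tree expansion of $u$. In Section \ref{main_ideas} we deduce Theorems \ref{thm_main} and \ref{thm_dim} from Theorem \ref{thm_coeff} and two lemmas on rational rotation numbers. Theorem \ref{thm_coeff} is proved in Section \ref{cut_section}, and the two lemmas in Section \ref{rational_section}. The short proof of Theorem \ref{thm_gevrey} is in the Appendix.

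\section{Notation and prerequisites}\label{prereq}

\subsection*{Notation}
Constants $C,C_1,C_2$ and those implied by $O$ and $\ll$ are absolute unless a dependence is indicated. The value of $C$ may change between occurrences. We write $\|x\|$ for the distance to the nearest integer, $[z^n]f$ for a Taylor coefficient, and $\osc_I f=\sup_I f-\inf_I f$. Fractions are reduced. We abbreviate
\[
L(n):=\log(20n),\qquad w_n:=w(n\alpha).
\]
The function $w$ is even and $1$-periodic, $\log w$ is convex between consecutive integers, and
\[
\max\Big(\frac14,\frac1{4\pi^2x^2}\Big)\le w(x)\le\frac1{16\|x\|^2}.
\]

\subsection*{Continued fractions}
For the following facts see \cite{khinchin}. Let $\alpha=[a_0;a_1,a_2,\ldots]$, with $p_{-1}=1$, $q_{-1}=0$ and $q_0=1$. For $k\ge0$,
\begin{equation}\label{cf}
\delta_{k-1}=a_{k+1}\delta_k+\delta_{k+1},\qquad q_k\delta_{k-1}+q_{k-1}\delta_k=1,\qquad \frac1{2q_k}\le\delta_{k-1}\le\frac1{q_k},
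\end{equation}
and $\|j\alpha\|\ge\delta_{k-1}$ for $1\le j<q_k$. Since $q_{k+2}\ge2q_k$,
\begin{equation}\label{geom}
\sum_{j\le k}q_j\ll q_k,\qquad\sum_{j\ge k}\frac1{q_j}\ll\frac1{q_k},\qquad\sum_{j\ge k}\frac{L(q_j)}{q_j}\ll\frac{L(q_k)}{q_k}.
\end{equation}
Two fractions $p/q$ and $p'/q'$ are \emph{neighbours} if $|pq'-p'q|=1$. If also $q'<q$, then $p'/q'$ is the penultimate convergent in one of the two expansions of $p/q$. It is then a convergent of every irrational between the two fractions.

We use the partial sums
\[
B_k(\alpha):=\sum_{0\le j<k}\delta_{j-1}\log\frac{\delta_{j-1}}{\delta_j},\qquad S_k:=\sum_{0\le j<k}\frac1{q_j}\log\frac{q_{j+1}}{q_j}.
\]
Both $\delta_{j-1}/\delta_j$ and $q_{j+1}/q_j$ lie in $[a_{j+1},a_{j+1}+1]$, and \eqref{cf} gives $0\le1/q_j-\delta_{j-1}\le1/(a_{j+1}q_j)$. Hence
\begin{equation}\label{Delta}
\Delta_j:=\delta_{j-1}\log\frac{\delta_{j-1}}{\delta_j}-\frac1{q_j}\log\frac{q_{j+1}}{q_j}=O\Big(\frac1{q_j}\Big).
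\end{equation}
For $p/q=[a_0;a_1,\ldots,a_k]$ the sum $B_k(p/q)$ is finite, and we denote it by $B^\flat(p/q)$. Both expansions of $p/q$ give the same value, because the last term vanishes when $a_k=1$.

\subsection*{The function $K$}
Clearly $K(m)+K(n)\le K(m+n)$. Moreover,
\begin{equation}\label{wK}
w_n\le n^2e^{K(n)-K(n-1)},\qquad n\ge1 .
\end{equation}
This is immediate if $\|n\alpha\|\ge1/(2n)$. Otherwise Legendre's theorem gives a $k$ with $q_k\mid n$ and $\|n\alpha\|\ge\delta_k$. Then $w_n\le q_{k+1}^2\le n^2(q_{k+1}/q_k)^2$, and \eqref{wK} follows from \eqref{Kdef}.

\subsection*{Coefficients and trees}
Put $E_n:=[z^n]e^{u(z)}=v_{n+1}$. Differentiating $e^u$ gives
\begin{equation}\label{Erec}
nE_n=\sum_{j=1}^nju_jE_{n-j}.
\end{equation}
Together with \eqref{rec}, this shows that
\begin{equation}\label{sandwich}
\tfrac14E_{n-1}\le u_n\le E_n .
\end{equation}
For a vertex $x$ of a rooted tree $T$, let $|T_x|$ be the number of descendants of $x$, including $x$. The exponential formula for labelled structures turns \eqref{rec} into the usual tree expansion (cf.\ \cite{bg})
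\begin{equation}\label{trees}
v_n(\alpha)=\frac1{n!}\sum_T\ \prod_{x\ne\text{root}}w(|T_x|\alpha),
\end{equation}
where $T$ runs over the rooted trees on $n$ labelled vertices. Including the factor of the root gives $u_n$. We also regard $w(|T_x|\alpha)$ as the weight of the edge from $x$ to its parent. Since $v_q$ involves only $w_1,\ldots,w_{q-1}$, the value $v_q(p/q)$ is finite and positive.

\section{The main ideas -- proof of Theorems \ref{thm_main} and \ref{thm_dim} from the technical results}\label{main_ideas}

In this section we assume Theorem \ref{thm_coeff}. It allows us to read off $\Upsilon(\alpha)$, with a small error, from the single coefficient $v_{q_k}$. This coefficient hardly depends on the partial quotients after $a_k$, which bounds the oscillation of $\Upsilon$ from above. An inequality for mediants bounds it from below.

As $n\to\infty$, we have $K(n)/n\to2S_\infty$, where $S_\infty=\lim S_k\le\infty$. So Theorem \ref{thm_coeff} and \eqref{sandwich} give
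\begin{equation}\label{radius}
\log r(\alpha)=-g(\alpha)-2S_\infty .
\end{equation}
For Brjuno numbers it follows that $\Upsilon(\alpha)=-g(\alpha)+2\sum_{j\ge0}\Delta_j$. By \eqref{Delta} this series converges for every irrational $\alpha$, and we use it to define $\Upsilon$ at all irrationals. For every $k\ge0$ we then have
\begin{equation}\label{trunc}
\Upsilon(\alpha)=-g(\alpha)-2S_k+2B_k(\alpha)+O(1/q_k).
\end{equation}
At rational points we define
\begin{equation}\label{rational_value}
\Upsilon(p/q):=2B^\flat(p/q)-\frac1q\log R(p/q),\qquad R(p/q):=\frac{q^3\,v_q(p/q)}{8\pi^2}.
\end{equation}

\begin{prop}\label{prop_approx}
If $p/q$ is a convergent of the irrational $\alpha$, then
\[
|\Upsilon(\alpha)-\Upsilon(p/q)|\ll L(q)^2/q .
\]
\end{prop}

\begin{proof}
Let $p/q=p_k/q_k$. By \eqref{Kdef}, $K(q-1)=2qS_k+O(L(q))$. Hence Theorem \ref{thm_coeff} with $n=q$ and \eqref{trunc} give
\[
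\Upsilon(\alpha)=2B_k(\alpha)-\frac1q\log v_q(\alpha)+O\big(L(q)^2/q\big).
\]
It remains to replace $\alpha$ by $p/q$ on the right. Let $\xi$ vary between these two points, whose distance is less than $q^{-2}$.

For $j<k$, the function $\delta_j(\xi)=|q_j\xi-p_j|$ is affine with slope $\pm q_j$, and it lies in $[1/(2q_{j+1}),1/q_{j+1}]$. So the $j$-th term of $B_k(\xi)$ has derivative $O(q_{j+1})$. By \eqref{geom}, $B_k(\alpha)=B^\flat(p/q)+O(1/q)$.

For $1\le j<q$, the point $j\xi$ is less than $1/q$ away from $jp/q$, so it crosses no integer. We claim that $\|j\xi\|\ge\frac12\|jp/q\|$. This is clear if $\|jp/q\|\ge2/q$. If $\|jp/q\|=1/q$, it holds at both endpoints because $\|j\alpha\|\ge1/(2q)$, and then in between by concavity. Since $|(\log w)'(x)|\le2/\|x\|$, we get
\[
|\log w(j\alpha)-\log w(jp/q)|\ll\frac{j}{q^2\|jp/q\|}.
\]
A tree with $q$ vertices has at most $q/j$ vertices with $|T_x|=j$. Thus \eqref{trees} yields
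\[
|\log v_q(\alpha)-\log v_q(p/q)|\ll\frac1q\sum_{j=1}^{q-1}\frac1{\|jp/q\|}\ll L(q).
\]
Finally, $\log R(p/q)=\log v_q(p/q)+O(L(q))$.
\end{proof}

The next two lemmas are proved in Section \ref{rational_section}. The first is a coefficientwise form of the limit at resonances studied in \cite{bms}.

\begin{lem}\label{lem_limit}
Fix $p/q$ and an integer $J\ge1$, and put $\tau=R(p/q)/q^2$. Then
\[
\lim_{\alpha\to p/q}(q\alpha-p)^{2J}E_{Jq}(\alpha)=[t^J](1-\tau t)^{-2/q}.
\]
\end{lem}

\begin{lem}\label{lem_mediant}
Let $p/q$ and $p'/q'$ be neighbours with $q'<q<2q'$, and put $P=p+p'$, $Q=q+q'$. Then
\[
Q\,\Upsilon(P/Q)\le q\,\Upsilon(p/q)+q'\,\Upsilon(p'/q')-1 .
\]
In particular, the oscillation of $\Upsilon$ on the closed interval between the two fractions is at least $1/Q$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm_main}, assuming Theorem \ref{thm_coeff} and Lemmas \ref{lem_limit} and \ref{lem_mediant}]
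We begin with continuity. Let $\alpha$ tend to $p/q$ from one side through irrationals. Then eventually $p/q=p_k/q_k$ with $k$ and $a_0,\ldots,a_k$ fixed, while $q_{k+1}\to\infty$. Fix $J\ge1$. Once $q_{k+1}>Jq$, we have $K(Jq)=2JqS_{k+1}+O(L(q))$. Theorem \ref{thm_coeff} with $n=Jq+1$ and \eqref{trunc} with index $k+1$ give
\[
\Upsilon(\alpha)=2B_{k+1}(\alpha)-\frac{\log E_{Jq}(\alpha)}{Jq}+O\Big(\frac{L(Jq)^3}{Jq}\Big).
\]
Since $\delta_{k-1}=1/q+O(\delta_k)$, we have $B_{k+1}(\alpha)=B^\flat(p/q)-q^{-1}\log(q\delta_k)+o(1)$. By Lemma \ref{lem_limit} the terms in $\log\delta_k$ cancel, leaving
\[
\Upsilon(\alpha)=2B^\flat(p/q)-\frac{2\log q}q-\frac{\log\big([t^J](1-\tau t)^{-2/q}\big)}{Jq}+O\Big(\frac{L(Jq)^3}{Jq}\Big)+o(1).
\]
The $J$-th root of the coefficient tends to $\tau$. Letting first $\alpha\to p/q$ and then $J\to\infty$, we obtain $\Upsilon(\alpha)\to\Upsilon(p/q)$.

By Proposition \ref{prop_approx}, the restriction of $\Upsilon$ to the irrationals is continuous. So at every real point, $\Upsilon$ equals its limit along the irrationals. Hence $\Upsilon$ is continuous on $\R$.

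Now let $I$ be the closed interval between two neighbours with denominators $q'\le q$. An endpoint with denominator $q'$ is a convergent of all irrationals in $I$ (the left one if $q=q'=1$). Proposition \ref{prop_approx} and continuity give
\begin{equation}\label{osc}
\osc_I\Upsilon\ll L(q')^2/q' .
\end{equation}
For irrational $\alpha$, let $I_k$ be the interval between the neighbours $p_k/q_k$ and $(p_k+p_{k-1})/(q_k+q_{k-1})$. It contains $\alpha$ and has length at most $q_k^{-2}$.

To prove (i), suppose that $|\alpha-p/q|\ge cq^{-\mu}$ for all fractions, where $c>0$ and $\mu\ge2$. Then $q_{k+1}\le q_k^{\mu-1}/c$, and $\alpha$ is at distance at least $c(2q_k)^{-\mu}$ from the endpoints of $I_k$. As $\Upsilon$ is bounded, we may assume that $|h|$ is small. Let $k$ be maximal with $c(2q_k)^{-\mu}>|h|$. Then $\alpha+h\in I_k$ and
\[
|h|\ge c(2q_{k+1})^{-\mu}\gg_{c,\mu}q_k^{-\mu(\mu-1)}.
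\]
By \eqref{osc},
\[
|\Upsilon(\alpha+h)-\Upsilon(\alpha)|\ll_{c,\mu}|h|^{1/(\mu(\mu-1))}\log^2(1/|h|).
\]
For Roth type we take $\mu$ close to $2$, and for badly approximable $\alpha$ we take $\mu=2$.

To prove (ii), note that for $k\ge2$ the endpoints of $I_k$ satisfy the hypothesis of Lemma \ref{lem_mediant}, with $Q<3q_k$. So there is a point $\beta\in I_k$ with
\[
|\Upsilon(\beta)-\Upsilon(\alpha)|\ge\frac1{6q_k}\ge\frac16|\beta-\alpha|^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dim}, under the same assumptions]
Let $I$ be the given interval. In this proof, constants may depend on $I$. For a large integer $N$, divide $I$ by the grid of mesh $h=N^{-2}$, and let $V$ be the sum of the oscillations of $\Upsilon$ over the pieces. By continuity, the graph meets $V/h+O(1/h)$ grid squares of side $h$. It therefore suffices to show that
\[
N\ll V\ll N L(N)^3 .
\]

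For the upper bound we use the Farey dissection of order $N$. An interval of this dissection with denominators $q'\le q$ has $N/2<q\le N$ and length $1/(qq')$, so it meets $O(N/q')$ pieces. For a given $q'$, there are $O(q')$ such intervals meeting $I$. By \eqref{osc},
\[
V\ll\sum_{q'\le N}q'\cdot\frac N{q'}\cdot\frac{L(q')^2}{q'}\ll NL(N)^3 .
\]

For the lower bound, choose an irrational in the interior of $I$ and an index $j$ with $I_j\subset I$. The map $M(x)=(p_j+p_{j-1}x)/(q_j+q_{j-1}x)$ sends $[0,1]$ onto $I_j$ and preserves neighbours. The denominator of $M(b/d)$ is $d(q_j+q_{j-1}b/d)$.

There are $\gg N^2$ coprime pairs $(d,d')\in[0.9N,N]\times[0.6N,0.7N]$. Each is the pair of denominators of two consecutive Farey fractions of order $N$ in $[0,1]$. The images of these fractions under $M$ have denominators of order $N$, with ratio $(d/d')(1+O(N^{-2}))\in(1,2)$. By Lemma \ref{lem_mediant}, we obtain $\gg N^2$ non-overlapping intervals in $I$, each of length $\gg h$ and with oscillation $\gg1/N$. Every piece meets $O(1)$ of them, so $V\gg N$.
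\end{proof}

\section{Cutting and gluing -- proof of Theorem \ref{thm_coeff}}\label{cut_section}

Fix an irrational $\alpha$ and put
\[
y_0:=0,\qquad y_n:=\log v_n-K(n-1)\quad(n\ge1),\qquad g:=\limsup_{n\to\infty}\frac{y_n}n .
\]
Then $y_1=0$ and
\begin{equation}\label{y2}
-\log(4\pi^2)\le y_2\le0 .
\end{equation}
Indeed, $v_2=w_1$, so the upper bound is \eqref{wK}. If $k$ is the last index with $q_k=1$, then $K(1)=2\log q_{k+1}$ and $w_1\ge(2\pi\delta_k)^{-2}$, which gives the lower bound.

\subsection{Cutting}
Removing a branch from a tree shifts the arguments of all weights on the path from that branch to the root. This is the obstacle to bounding a coefficient by a product of earlier ones. We overcome it by a partial fraction expansion, which recentres the path at one of its own vertices at polynomial cost.

\begin{lem}\label{lem_cut}
Every $n\ge2$ is a sum of at most six integers $n_i\in[1,2n/3]$ such that
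\[
y_{n+1}\le\sum_iy_{n_i+1}+CL(n).
\]
\end{lem}

\begin{proof}
Let $m=\lfloor n/2\rfloor$ and $F_a=[z^a]\exp(\sum_{j\le m}u_jz^j)$. A partition of $a\le n$ has at most one part larger than $m$, so
\begin{equation}\label{EF}
E_a=F_a+\sum_{m<j\le a}u_jE_{a-j},\qquad 0\le a\le n .
\end{equation}
For $m<j\le n$, this gives $u_j=w_j\big(F_{j-1}+\sum_{m<i<j}u_iv_{j-i}\big)$. Iterating,
\begin{equation}\label{Gamma}
u_j=\sum_{m<i\le j}F_{i-1}\Gamma(i,j),\qquad
\Gamma(i,j):=\sum_{i=s_0<\dots<s_d=j}\ \prod_{\nu=0}^dw_{s_\nu}\prod_{\nu=1}^dv_{s_\nu-s_{\nu-1}},
\end{equation}
where the last sum is over chains of integers of any length $d\ge0$.

Put $\ell_0=1$ and $\ell_c=cu_c$ for $c\ge1$. From $zv'=v(1+zu')$ we get $\ell_c=w_c\sum_{0\le i<c}\ell_iv_{c-i}$ for $c\ge1$. Therefore
\begin{equation}\label{ell}
\ell_c=\sum_{0=t_0<\dots<t_d=c}\ \prod_{\nu=1}^dw_{t_\nu}v_{t_\nu-t_{\nu-1}} .
\end{equation}

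For a chain in \eqref{Gamma}, the numbers $\zeta_\nu=\exp(2\pi\sqrt{-1}\,s_\nu\alpha)$ are distinct and different from $1$. Hence
\[
\prod_{\nu=0}^d\frac1{1-\zeta_\nu}=\sum_{\nu=0}^d\frac1{1-\zeta_\nu}\prod_{\kappa\ne\nu}\frac1{\zeta_\nu-\zeta_\kappa}.
\]
Taking squared moduli and applying the Cauchy--Schwarz inequality, with $d+1\le n$, we find
\[
\prod_{\nu=0}^dw_{s_\nu}\le n\sum_{\nu=0}^dw_{s_\nu}\prod_{\kappa\ne\nu}w_{|s_\kappa-s_\nu|}.
\]
We insert this into \eqref{Gamma} and fix the value $s=s_\nu$. The numbers $s_\kappa-s$ with $\kappa\ge\nu$ form an arbitrary chain from $0$ to $j-s$. The numbers $s-s_\kappa$ with $\kappa\le\nu$ form an arbitrary chain from $0$ to $s-i$. The gaps are unchanged, so \eqref{ell} gives
\[
\Gamma(i,j)\le n\sum_{s=i}^jw_s\,\ell_{s-i}\,\ell_{j-s}.
\]
By \eqref{sandwich}, $\ell_c\le nE_c$ for $c\le n$. Using \eqref{EF} with $a=n$, we conclude that
\begin{equation}\label{Ebound}
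E_n\le F_n+n^3\sum_{m<i\le s\le j\le n}F_{i-1}E_{s-i}\,w_s\,E_{j-s}E_{n-j}.
\end{equation}

Next we show that
\begin{equation}\label{Fbound}
F_a\le\sum_{\substack{b+b'=a\\0\le b,b'\le2n/3}}E_bE_{b'},\qquad 0\le a\le n .
\end{equation}
The left side is the sum of $\prod_ju_j^{e_j}/e_j!$ over the partitions of $a$ into parts at most $n/2$, where $e_j$ is the multiplicity of $j$. Each such partition can be divided into two partitions with sums at most $2n/3$. This is trivial if $a\le2n/3$. Otherwise we separate a single part of size at least $n/3$ or, if there is none, collect parts until their sum first reaches $n/3$. The two partitions determine the original one, and $(e+e')!\ge e!\,e'!$. This proves \eqref{Fbound}.

After substituting \eqref{Fbound} into \eqref{Ebound}, there are $O(n^4)$ terms, and every factor $E_c$ has $c\le2n/3$. Terms coming from $F_n$ have two such factors, with $b+b'=n$ and $K(b)+K(b')\le K(n)$. The other terms have five, whose indices add up to $n-1$. For these, $b+b'+(s-i)=s-1$, so \eqref{wK} and superadditivity give
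\[
K(b)+K(b')+K(s-i)+\log w_s+K(j-s)+K(n-j)\le K(n)+2\log n .
\]
We now take the largest term and use $y_{c+1}=\log E_c-K(c)$. Zero indices can be dropped, as $y_1=0$. If the indices add up to $n-1$, we add a part equal to $1$, which costs $O(1)$ by \eqref{y2}.
\end{proof}

\begin{lem}\label{lem_iterate}
Let $N\ge1$ be an integer, $\gamma\in\R$ and $D\ge0$. If $y_{m+1}\le\gamma m+D$ for $1\le m\le N$, then
\[
g\le\gamma+C\,\frac{D+L(N)}N .
\]
In particular, $g\le C$.
\end{lem}

\begin{proof}
Starting from $n>N$, split every part larger than $N$ by Lemma \ref{lem_cut} until none is left. Among the parts that occur with size in $(M,3M/2]$, none arises from another, so there are at most $n/M$ of them. We sum over $M=(3/2)^jN$, $j\ge0$. There are at most $3n/N$ splittings and at most $18n/N$ final parts, and the errors add up to $O(nL(N)/N)$. Thus
\[
y_{n+1}\le\gamma n+Cn(D+L(N))/N .
\]
For the last assertion take $N=1$ and $\gamma=D=0$, which is allowed by \eqref{y2}.
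\end{proof}

\subsection{Gluing}
For the opposite direction we keep a single term of \eqref{Erec}, as in the lower bounds of \cite{davie,cm}.

\begin{lem}\label{lem_glue}
Let $m,m'\ge1$ and $s=m+m'$.
\begin{enumerate}
\item[(a)] If $s\le q_k$, then $y_s\ge y_m+y_{m'}-3L(q_k)$.
\item[(b)] If $s\le q_{k+1}$ and $q_k$ divides $m'$ or $s$, then $y_s\ge y_m+y_{m'}-3L(s)$.
\item[(c)] If $q_k\mid m$, $j\ge1$ and $jm\le q_{k+1}$, then $y_{jm}\ge j\,(y_m-6L(m))$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{Erec} with $n=s-1$, we have $v_s\ge w_{m'}v_mv_{m'}/s$. Hence
\[
y_s\ge y_m+y_{m'}+\log\frac{w_{m'}}s-2\sum_{i\ge0}c_i\log\frac{q_{i+1}}{q_i},
\]
where
\[
c_i=\Big\lfloor\frac{s-1}{q_i}\Big\rfloor-\Big\lfloor\frac{m-1}{q_i}\Big\rfloor-\Big\lfloor\frac{m'-1}{q_i}\Big\rfloor\in\{0,1\}.
\]
In (a) we have $c_i=0$ for $i\ge k$. The same holds in (b) if $q_k\mid s$ and $q_k\nmid m'$. In both cases $w_{m'}\ge1/4$ shows that the loss is at most $\log(4sq_k^2)$, which is enough.

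In the remaining case of (b), $q_k\mid m'$ and $c_i=0$ for $i>k$, so the sum over $i$ costs at most $2\log q_{k+1}$. This is compensated by
\[
w_{m'}\ge(2\pi m'\delta_k/q_k)^{-2}\ge q_{k+1}^2/(2\pi s)^2,
\]
and the loss is at most $\log(4\pi^2s^3)\le3L(s)$.

For (c), put $f(j)=y_{jm}-3\log(90jm)$. If $j\ge2$, then $\lfloor j/2\rfloor\lceil j/2\rceil\ge2j^2/9$, so (b) gives $f(j)\ge f(\lfloor j/2\rfloor)+f(\lceil j/2\rceil)$. By induction $f(j)\ge jf(1)$, and (c) follows.
\end{proof}

\begin{lem}\label{lem_W}
For every $k\ge0$,
\[
W_k:=\delta_{k-1}\,y_{q_k}+\delta_k\,y_{q_{k-1}}\le g+C\,\frac{L(q_k)}{q_k}.
\]
In particular, $g\ge-C$.
\end{lem}

\begin{proof}
Since $q_{k+1}=a_{k+1}q_k+q_{k-1}$ and $L(q_{k+1})\ll a_{k+1}L(q_k)$, parts (b) and (c) of Lemma \ref{lem_glue} give
\[
y_{q_{k+1}}\ge a_{k+1}y_{q_k}+y_{q_{k-1}}-Ca_{k+1}L(q_k).
\]
For $k=0$ only (c) is needed. We multiply by $\delta_k$, add $\delta_{k+1}y_{q_k}$ and use \eqref{cf}. This yields $W_{k+1}\ge W_k-CL(q_k)/q_k$.

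For $k\ge1$, \eqref{cf} also shows that $W_k$ is a convex combination of $y_{q_k}/q_k$ and $y_{q_{k-1}}/q_{k-1}$. Hence $\limsup W_k\le g$, and summing with \eqref{geom} proves the inequality. The last assertion follows from $W_0=0$.
\end{proof}

\subsection{Passing to all indices}
We now know that $g=O(1)$. Put
\[
x_n:=y_n-ng .
\]
Lemma \ref{lem_glue} holds with $x$ in place of $y$, and we have to show that $x_{q_k}=O(L(q_k)^2)$ and $x_n=O(L(n)^3)$. We first find a large coefficient in every dyadic range, and then reach all indices by a greedy expansion. The same device, in the form of the Ostrowski expansion, gives lower bounds for Sudler products at all indices \cite{gkn,gh}.

We claim that for every integer $N\ge2$ and every $D\ge0$ there is an $m\in[2,N]$ with
\begin{equation}\label{good}
x_m\ge D-C_1\,\frac mN\,\big(D+L(N)\big).
\end{equation}
Put $D'=D+|g|$, and let $\gamma$ be the maximum of $(y_m-D')/(m-1)$ over $2\le m\le N$. Lemma \ref{lem_iterate}, applied with $N-1$ and $D'$, gives $\gamma\ge g-C(D+L(N))/N$. For a maximizing $m$ we have $x_m=(m-1)(\gamma-g)+D'-g$, and \eqref{good} follows.

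\begin{proof}[Proof of Theorem \ref{thm_coeff}]
\emph{Step 1: $x_n\ge-CL(q_k)^2$ for $0\le n\le q_k$.}
Write $\Lambda=L(q_k)$. Given $2\le N\le q_k$, choose $m$ by \eqref{good} with $D=3\Lambda$, and let $j=\lfloor N/m\rfloor$. Repeated use of Lemma \ref{lem_glue}(a) gives
\[
x_{jm}\ge j(x_m-3\Lambda)\ge-4C_1\Lambda .
\]
So $(N/2,N]$ contains an index at which $x\ge-C\Lambda$. This is also true for $N=1$, since $x_1=-g$. Subtracting such indices greedily, we write $n$ as a sum of $O(\Lambda)$ of them. Gluing these by Lemma \ref{lem_glue}(a) proves the claim.

\smallskip
\emph{Step 2: $x_{q_k}=O(L(q_k)^2)$.}
By Lemma \ref{lem_W} and \eqref{cf},
\[
\delta_{k-1}x_{q_k}+\delta_kx_{q_{k-1}}=W_k-g\le CL(q_k)/q_k .
\]
Step 1 bounds $x_{q_{k-1}}$ from below. As $\delta_k\le\delta_{k-1}$ and $\delta_{k-1}\ge1/(2q_k)$, we get $x_{q_k}\le CL(q_k)^2$. The lower bound is contained in Step 1.

\smallskip
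In the remaining steps, fix $n\ge1$, choose $k$ with $q_k\le n<q_{k+1}$, and write $q=q_k$. For $m\ge1$, let $m^+$ be the least multiple of $q$ with $m^+\ge m$. Lemma \ref{lem_glue}(b) and Step 1, applied to $m^+-m<q$, show that
\begin{equation}\label{round}
x_{m^+}\ge x_m-C_2L(m^+)^2\qquad\text{whenever }m^+\le q_{k+1}.
\end{equation}

\emph{Step 3: $x_n\ge-CL(n)^3$.}
Let $N$ be a multiple of $q$ with $2\le N\le n$. Choose $m$ by \eqref{good} with $D=(C_2+3)L(N)^2$. Then $m^+\le N$, and \eqref{round} gives
\[
x_{m^+}-3L(N)\ge-C\,\frac{m^+}N\,L(N)^2 .
\]
We glue $\lfloor N/m^+\rfloor$ copies of $m^+$ by Lemma \ref{lem_glue}(b). This gives a multiple of $q$ in $(N/2,N]$ at which $x\ge-CL(N)^2$. If $N=q=1$, the index $1$ has this property. Hence $n$ is a sum of $O(L(n))$ such multiples of $q$ and a remainder smaller than $q$. We apply Step 1 to the remainder and add the multiples one at a time by Lemma \ref{lem_glue}(b).

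\smallskip
\emph{Step 4: $x_n\le CL(n)^3$.}
If $q_{k+1}\le4n$, then Lemma \ref{lem_glue}(a) and Steps 1 and 2 give
\[
x_n\le x_{q_{k+1}}-x_{q_{k+1}-n}+3L(q_{k+1})\le CL(n)^2 .
\]
Otherwise $n^+\le2n<q_{k+1}$. Write $q_{k+1}=jn^++d$ with $0\le d<n^+$. By parts (b) and (c) of Lemma \ref{lem_glue},
\[
x_{q_{k+1}}\ge j\big(x_{n^+}-6L(n^+)\big)+x_d-3L(q_{k+1}).
\]
We have $q_{k+1}\le4jn$, and Step 3 applied to $d$ gives $x_d\ge-CL(n)^3$. With Step 2 we obtain
\[
x_{n^+}\le6L(n^+)+C\,\frac{L(4jn)^2+L(n)^3}j\le CL(n)^3 .
\]
By \eqref{round}, a bound of the same form holds for $x_n$.
\end{proof}

\section{Trees at rational rotation numbers}\label{rational_section}

\begin{proof}[Proof of Lemma \ref{lem_limit}]
Put $\theta=q\alpha-p$. Call a vertex $x$ of a rooted tree \emph{resonant} if $q$ divides $|T_x|$. If $|T_x|=jq$, its weight is $w(j\theta)\sim(2\pi j\theta)^{-2}$. The weights of the other vertices have finite limits as $\theta\to0$.

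Delete the edges from the resonant vertices to their parents. Each resonant vertex becomes the root of a component whose size is a positive multiple of $q$. Hence a tree with $n$ vertices has at most $\lfloor n/q\rfloor$ resonant vertices, and $u_n=O_{n,q}(\theta^{-2\lfloor n/q\rfloor})$.

If $n=jq$, there are $j$ resonant vertices exactly when all components have size $q$. Such a tree consists of an arbitrary rooted tree on $q$ vertices, each of which carries a set of smaller trees of the same kind. The attached trees do not change the numbers $|T_x|$ modulo $q$. So the weight of a non-resonant vertex tends to its weight at $p/q$, computed within its own component. By \eqref{trees} and the exponential formula, the limits $U_j=\lim\theta^{2j}u_{jq}$ satisfy
\[
U_j=\frac{v_q(p/q)}{(2\pi j)^2}\,[t^{j-1}]\exp\Big(q\sum_{i\ge1}U_it^i\Big).
\]
Since $\tau=qv_q(p/q)/(8\pi^2)$ and $[t^{j-1}](1-\tau t)^{-2}=j\tau^{j-1}$, induction gives $U_j=2\tau^j/(qj)$.

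In $E_{Jq}=[z^{Jq}]e^u$, only the partitions of $Jq$ into multiples of $q$ reach the order $\theta^{-2J}$. The required limit is therefore
\[
[t^J]\exp\Big(\sum_{j\ge1}U_jt^j\Big)=[t^J](1-\tau t)^{-2/q}.\qedhere
\]
\end{proof}

In the last proof we average over the endpoints of an edge. This averaging underlies the cancellations in Lindstedt series \cite{eliasson,bg}. Combined with the convexity of $\log w$, it gives an inequality with no error term.

\begin{proof}[Proof of Lemma \ref{lem_mediant}]
Put $\alpha=P/Q$ and $\theta=q\alpha-p$. Then $|\theta|=1/Q$ and $q'\alpha-p'=-\theta$. We first show that
\begin{equation}\label{graft}
v_Q(P/Q)\ge q'\,w(1/Q)\,v_q(p/q)\,v_{q'}(p'/q').
\end{equation}
In \eqref{trees} we keep only the trees that have a vertex $x$ with $|T_x|=q$. Such a vertex is unique because $q>Q/2$. So each of these trees arises exactly once by choosing $q$ of the $Q$ labels, a rooted tree $T'$ on the other $q'$ labels, and an unrooted tree $T''$ on the chosen ones, and then joining a vertex $x'$ of $T'$ to a vertex $x$ of $T''$. The joining edge has weight $w(\theta)$.

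Fix $T'$ and $T''$, and choose $x'$ and $x$ uniformly and independently. Let $A$ be one of the two sides of an edge of $T''$. As $w$ is even and periodic, the weight of this edge is
\[
w\Big(|A|\frac pq+\theta\Big(\frac{|A|}q-\mathbf 1_{x\in A}\Big)\Big).
\]
For an edge of $T'$, let $A$ be the side in $T'$ that does not contain the root. Its weight is
\[
w\Big(|A|\frac{p'}{q'}+\theta\Big(\mathbf 1_{x'\in A}-\frac{|A|}{q'}\Big)\Big).
\]
In both cases the term containing $\theta$ has mean zero and modulus less than $1/Q$, while the other term is at distance at least $1/q$ from the integers. By Jensen's inequality, the expected logarithm of the weight is at least $\log w(|A|p/q)$, respectively $\log w(|A|p'/q')$.

By convexity of the exponential, the expected product of all these weights is at least the weight of $T''$ at $p/q$ times the weight of $T'$ at $p'/q'$. The weight of $T''$ at $p/q$ does not depend on its root, so summing it over $T''$ and $x$ gives $q!\,v_q(p/q)$. Summing over all choices, we get
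\[
Q!\,v_Q(P/Q)\ge\binom Qq\cdot q!\,v_q(p/q)\cdot w(\theta)\cdot q'\cdot q'!\,v_{q'}(p'/q'),
\]
which is \eqref{graft}. We have $w(1/Q)\ge Q^2/(4\pi^2)$, and $q^3q'^2\le\frac{108}{3125}Q^5$ by the inequality of arithmetic and geometric means. Hence
\begin{equation}\label{Rineq}
R(P/Q)\ge\frac{2Q^5}{q^3q'^2}\,R(p/q)R(p'/q')\ge57\,R(p/q)R(p'/q').
\end{equation}

It remains to compare the Brjuno sums. Write $p/q=[a_0;a_1,\ldots,a_k]$ with $p_{k-1}/q_{k-1}=p'/q'$. The hypothesis $q'<q<2q'$ forces $k\ge2$ and $a_k=1$, and we have $P/Q=[a_0;a_1,\ldots,a_k,1]$. For each of the three fractions $b/d$, put $e_j=|q_jb-p_jd|$. Then
\[
d\,B^\flat(b/d)=\sum_{j\ge0}\varphi(e_{j-1},e_j),\qquad\varphi(s,t):=s\log(s/t),
\]
where the sum ends at $j=k-2$ for $p'/q'$, at $j=k-1$ for $p/q$, and at $j=k$ for $P/Q$.

For $-1\le j\le k-2$, the sign of $q_jb-p_jd$ is the same for all three fractions. So the value of $e_j$ for $P/Q$ is the sum of its values for $p/q$ and $p'/q'$. The function $\varphi$ is convex and homogeneous of degree one, hence subadditive, and this handles the terms with $j\le k-2$. The remaining terms are $\varphi(1,1)=0$ for $p/q$, and $\varphi(2,1)+\varphi(1,1)=2\log2$ for $P/Q$. Therefore
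\[
QB^\flat(P/Q)\le qB^\flat(p/q)+q'B^\flat(p'/q')+2\log2 .
\]
Together with \eqref{rational_value} and \eqref{Rineq}, this gives
\[
Q\Upsilon(P/Q)-q\Upsilon(p/q)-q'\Upsilon(p'/q')\le\log\frac{16}{57}<-1 .\qedhere
\]
\end{proof}

\section*{Appendix. Proof of Theorem \ref{thm_gevrey}}

Write $r=r(\alpha)$ and $\sigma_k=\sum_{j>k}q_j^{-1}\log q_{j+1}$. A periodic function is of Gevrey class $s$ if and only if its Fourier coefficients are $O(\exp(-c|n|^{1/s}))$ for some $c>0$. By \eqref{sandwich}, the numbers $u_nr^n$ satisfy such a bound if and only if the numbers $E_nr^n$ do. Theorem \ref{thm_coeff} and \eqref{radius} give
\[
\log(E_nr^n)=-2\sum_{j\ge0}\Big\{\frac n{q_j}\Big\}\log\frac{q_{j+1}}{q_j}+O\big(L(n)^3\big),
\]
where $\{\cdot\}$ is the fractional part.

Let $q_k\le n<q_{k+1}$. The terms with $j<k$ add up to $O(L(n))$. By \eqref{geom}, those with $j>k$ add up to $n\sigma_k+O(L(n))$. The term $j=k$ is non-negative, and it vanishes for $n=q_k$. Thus
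\[
\log(E_nr^n)\le-2n\sigma_k+CL(n)^3,\qquad\log(E_{q_k}r^{q_k})=-2q_k\sigma_k+O\big(L(q_k)^3\big).
\]
The second formula shows that the condition of the theorem is necessary. Conversely, if $\sigma_k\ge cq_k^{1/s-1}$ for all large $k$, then $n\sigma_k\ge cn^{1/s}$ for $n\ge q_k$, and the first formula gives the required decay. \qed

\end{document}
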